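\documentclass[a4paper,11pt]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{assumptionL}{Assumption L}
\newtheorem*{assumptionS}{Assumption S}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\by}{\boldsymbol{y}}
\newcommand{\bq}{\boldsymbol{q}}
\newcommand{\bw}{\boldsymbol{w}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\tG}{\widetilde{\Gamma}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dist}{dist}

\title{Deterministic integration without decaying weights for elliptic PDEs with locally supported random coefficients}
\author{Claude}
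\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Expected outputs of the diffusion problem are studied for random coefficients built from about $M^d$ locally supported functions with independent parameters, $1/M$ being the correlation length. The dimension-independent error bounds known for quasi-Monte Carlo and sparse-grid methods require these functions to decay. Here it is shown that no decay is needed for fast integration. For bounded parameters, piecewise polynomial data and any fixed contrast, a deterministic algorithm is constructed that attains the error $\ep$ in $CM^d\exp(\ln^\theta(M/\ep))$ operations, spatial discretisation included, where $\theta=\theta(d)<1$. For stationary coefficients the factor $M^d$ disappears. As a consequence, the effective coefficient of stochastic homogenisation can be computed at cost $\mathcal O(\ep^{-\delta})$ for every $\delta>0$, whereas sampling methods need about $\ep^{-2}$ operations. The same bounds are derived for a log-normal model with separated inclusions.
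\end{abstract}

\noindent\textbf{\textit{Keywords:}} Partial differential equations with random coefficients, High dimensional integration, Local supports, Stochastic homogenisation, Computational complexity

\section{Introduction}
We study the cost of computing expected outputs of the diffusion problem
\begin{equation}\label{eq:PDE}
-\nabla\cdot(a(x,\by)\nabla u(x,\by))=f(x)\quad\text{in }D=(0,1)^d,\qquad u=0\quad\text{on }\partial D,
\end{equation}
whose coefficient depends on independent random parameters $\by=(y_1,\dots,y_s)$ through
\begin{equation}\label{eq:coeff}
a(x,\by)=\Psi\Big(\psi_0(x)+\sum_{j=1}^s y_j\psi_j(x)\Big).
\end{equation}
Here $\Psi$ is the identity or the exponential function. The first choice is the affine case, and the second, with normal parameters, is the log-normal case. The equation is understood weakly in $V=H^1_0(D)$, and the output is $\G(u)=\int_Dgu\dd x$.

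Quasi-Monte Carlo (QMC) methods are known to compute $\E[\G(u)]$ faster than Monte Carlo sampling when the parameters are of decreasing importanc. Graham et al.\ \cite{GKNSSS} proved this in the log-normal case. Kazashi \cite{Kaz} and Herrmann and Schwab \cite{HS} then showed how to benefit from local supports of the $\psi_j$, as did Gantner et al.\ \cite{GHS} in the affine case. The hypothesis of \cite{Kaz}, which comes from Bachmayr et al.\ \cite{BCDM}, is
\begin{equation}\label{eq:B}
\sup_{x\in D}\sum_{j\ge1}\rho_j|\psi_j(x)|<\ln2,\qquad(1/\r_j)\in\ell^q\quad\text{for some }q\le1,
\end{equation}
and the weights of the lattice rule are derived from $(\rho_j)$. Higher order methods \cite{NN}, and recent work on digital nets, Gevrey inputs and sparse grids \cite{POH,DLC,DNPS}, all retain a decay condition of this type.

A medium with short correlation length $1/M$ has no such decay. It has about $M^d$ parameters of equal importance, one or a few in each cell of a grid, and the error constant of \cite{Kaz} is then exponential in $M^d$. Systems with finitely overlapping supports, such as indicator functions of a partition, are mentioned at the end of \cite[Section~5]{Kaz} but are not pursued there. The methods available in this regime are based on sampling.

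The same is true in the limit $M\to\infty$, where the quantity of interest is the effective coefficient $\bar a$. Following the variance estimates of Gloria and Otto \cite{GO}, algorithms that compute $\bar a$ to accuracy $\ep$ in about $\ep^{-2}$ operations were found by Mourrat \cite{Mou} and Hannukainen et al.\ \cite{HMS}. This order is optimal for methods that learn about the medium only from a realisation \cite{Mou}. Selecting representative samples improves the constant \cite{Fis}, and expansions in the density of defects \cite{ALB,DG} give deterministic approximations for weakly random media. To our knowledge, no exponent below $2$ has been proved for general media in this class.

We make three contributions. First, for bounded parameters and piecewise polynomial data we construct a deterministic algorithm that computes any fixed moment of $\G(u)$ to accuracy $\ep$ in
\[
CM^d\exp\big(\ln^\theta(M/\ep)\big)\le C_\delta\,M^{d+\delta}\ep^{-\delta}\qquad(\delta>0\text{ arbitrary})
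\]
operations, for any $\theta\in(6d/(6d+1),1)$; see Theorem~\ref{thm:main}. No decay and no smallness of the contrast are assumed. The cost is thus almost linear in the size of the input, and the convergence is faster than any algebraic rate. Secondly, for stationary coefficients the factor $M^d$ can be omitted, and $\bar a$ can be computed in $C\exp(\ln^\theta(1/\ep))$ operations (Theorem~\ref{thm:hom}). This is consistent with \cite{Mou}, since our algorithm is given the law of the medium. Thirdly, we transfer these bounds to log-normal inclusions with any fixed variance (Theorem~\ref{thm:logn}). Normal parameters whose functions $\psi_j$ have touching or overlapping supports are not covered.

The idea is as follows. Put $L=\ln(M/\ep)$. The Neumann series in the contrast, which in this context goes back to Brown \cite{Bro}, expresses the output as a sum over walks on the cells with $\mathcal O(L)$ steps of arbitrary length. There are far too many walks to list. However, each of them visits few cells, so any box can be cut in two along a hyperplane near which the walk has few visits. The remaining steps across this hyperplane can be expanded in a small number of polynomials, and by independence the two halves can then be averaged separately. The cut has to depend on the walk. In order to count every walk exactly once, we choose the cut by a rule whose outcome is certified by $\mathcal O(\ln L)$ integers.

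The expansion of long steps is that of the fast multipole method \cite{GR}. Dynamic programming over cuts that are rarely crossed is familiar from Arora's work \cite{Aro}, and Zbarsky \cite{Zba} used sparse cuts to count self-avoiding walks in subexponential time. The latter is the closest precedent that we know of. It concerns nearest-neighbour steps, whereas here the steps are weighted by a singular integral kernel and all length scales contribute.

Section~\ref{sec:setting} states the assumptions. In Section~\ref{sec:walks} the problem is reduced to a sum over walks, which is evaluated in Section~\ref{sec:cost}. Section~\ref{sec:appl} contains the two applications, and Section~\ref{sec:concl} lists what remains open.

\section{Setting}\label{sec:setting}
Let $d,M\ge1$ be integers, and divide $D$ into $M^d$ congruent cubes, called \emph{cells}. We write $|\cdot|$ for the maximum norm on $\mathbb C^d$. A single integer $\kappa\ge2$ bounds all the data.

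\begin{assumptionL}
The parameters $y_j$ are independent and take values in $[-1,1]$. Moreover:
\begin{enumerate}
\item[(l1)] each $\psi_j$, $j\ge1$, is supported in a cube of $\kappa^d$ cells, and on each cell at most $\kappa$ of these functions are non-zero;
\item[(l2)] $f$, $g$ and all $\psi_j$, $j\ge0$, are bounded by $\kappa$, and are polynomials of degree at most $\kappa$ on each of the $\kappa^d$ congruent subcubes of each cell;
\item[(l3)] $\kappa^{-1}\le a(x,\by)\le\kappa$ for all $x\in D$ and $\by\in[-1,1]^s$;
\item[(l4)] for every $j$ and $n\ge2$ one can produce, in $n^\kappa$ operations, a finitely supported probability measure on $[-1,1]$ that reproduces $\E[T_i(y_j)]$, $i\le n$, within $e^{-n}$. Here $T_i$ is the Chebyshev polynomial of degree $i$.
\end{enumerate}
\end{assumptionL}

The functions may be discontinuous, and the laws of the $y_j$ may differ. Condition (l4) only says that these laws are known; Gauss quadrature rules satisfy it. Examples are random checkerboards and B-spline expansions with uniform, discrete or truncated normal parameters. For some results we add the following.

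\begin{assumptionS}
After a dilation that turns the cells into unit cubes, $\psi_0$ is $\Z^d$-periodic, and $(\psi_j)_{j\ge1}$ consists of the non-zero restrictions to $D$ of all integer translates of finitely many functions. Parameters that belong to translates of the same function have the same law. The data $f$ and $g$ are polynomials on $D$.
\end{assumptionS}

Besides the moments $\E[\G(u)^r]$, we consider the mean of the apparent conductivity $A_M$. This is the symmetric matrix defined by
\begin{equation}\label{eq:AM}
e\cdot A_Me=\min_{v\in V}\int_Da\,(e+\nabla v)\cdot(e+\nabla v)\dd x,\qquad e\in\R^d.
\end{equation}
Errors in matrices are measured entrywise.

The cost of an algorithm is the number of arithmetic operations and comparisons of real numbers. There is no precomputation and no oracle for solving PDEs. The constants $C$ and $c$ are positive, may change from line to line, and depend only on $d$, $\kappa$, $r$ and $\theta$. Throughout, $0<\ep\le1/2$ and
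\[
L:=\ln(M/\ep).
\]
By decreasing $\ep$ we may assume that $L$ exceeds any given constant.

\section{Reduction to a sum over walks}\label{sec:walks}
In this section and the next we suppose that Assumption L holds. We first put both quantities of interest in one form. Given vector fields $\bq$ and $\bq'$, let $u\in V$ solve $\nabla\cdot(a\nabla u+\bq)=0$, and consider $-\int_D\bq'\cdot\nabla u$.
\begin{itemize}
\item If $\bq=e_1\int_0^{x_1}f$ and $\bq'=e_1\int_0^{x_1}g$, this number is $\G(u)$.
\item If $\bq=ae_i$ and $\bq'=ae_{i'}$, it is $\delta_{ii'}\int_Da-(A_M)_{ii'}$.
\end{itemize}
The mean of $\int_Da$ is a sum over the cells of integrals of bounded dimension with piecewise entire integrands. Each of them costs $L^C$ operations, and under Assumption S they are all equal.

Until the end of Section~\ref{sec:cost} we dilate the domain, so that $D=(0,M)^d$ and the cells are unit cubes. Let $\Gamma$ be the orthogonal projection of $L^2(D)^d$ onto $\nabla V$, and put
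\[
b:=1-\frac a{2\kappa}\in[\tfrac12,\beta],\qquad\beta:=1-\frac1{2\kappa^2}.
\]
The field $\bw:=-2\kappa\nabla u$ satisfies $\bw=\Gamma(b\bw+\bq)$. The number above equals $F/(2\kappa M^d)$, where
\begin{equation}\label{eq:F}
F:=\langle\bq',\bw\rangle=\sum_{n\ge2}\big\langle\bq',\Gamma(b\Gamma)^{n-2}\bq\big\rangle .
\end{equation}
It therefore suffices to approximate $\E[F^r]$ within $3e^{-L}$.

We describe $\Gamma$ by the method of images. A \emph{type} is a diagonal matrix $\sigma$ with entries $\sigma_i=\pm1$. Let $|z|_*$ be the distance from $z$ to $2M\Z^d$. For $x,x'\in D$ we have
\begin{equation}\label{eq:dist}
|x-\sigma x'|_*\ge|x-x'|,\qquad\text{and}\qquad|x-\sigma x'|_*\ge\dist(x_i,\{0,M\})\quad\text{if }\sigma_i=-1.
\end{equation}

\begin{lem}\label{lem:kernel}
We have $\Gamma=\sum_\sigma\Gamma^\sigma$, where $\|\Gamma^\sigma\|\le1$, and where $\Gamma^\sigma$ has the kernel $\det\sigma\ \kk(x-\sigma x')\,\sigma$ on the set $|x-\sigma x'|_*>0$. There is a constant $C_1\ge4$ such that, for real $z$ with $|z|_*>0$, the matrix-valued function $\kk$ extends holomorphically to $\{\zeta:|\zeta-z|\le2|z|_*/C_1\}$ and is bounded there by $C|z|_*^{-d}$. Furthermore $\|\Gamma\|_{L^4\to L^4}\le C$.
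\end{lem}
\begin{proof}
Extend a field $\xi$ from $D$ to the torus $\R^d/2M\Z^d$ by $\xi(\sigma x)=\det\sigma\ \sigma\xi(x)$, which is the symmetry of the gradient of an odd function. Then $\Gamma\xi$ is the restriction to $D$ of $\nabla\Delta^{-1}\nabla\cdot\xi$. Let $\Gamma^\sigma\xi$ be the contribution of the part of $\xi$ on $\sigma D$.

The operator $\nabla\Delta^{-1}\nabla\cdot$ is an orthogonal projection and a matrix of second order Riesz transforms, which gives the norm bounds. Its convolution kernel $\kk$ is, up to sign, the Hessian of the periodic Green function. Thus $\kk$ is harmonic off $2M\Z^d$, and by scaling it is bounded by $C|z|_*^{-d}$ uniformly in $M$. The extension follows from the interior derivative estimates for harmonic functions.
\end{proof}

Next we discretise. Let $P:=\lceil L\ln^2L\rceil$. Between any two consecutive points of $\kappa^{-1}\Z$ we place the same geometric mesh. It has two end intervals of length $\delta_0=e^{-C_2L}$, and $\mathcal O(L)$ further intervals $I$ with $|I|\le c_2\dist(I,\kappa^{-1}\Z)$. Let $\Pi$ be the orthogonal projection onto the fields that are polynomials of degree at most $P$ in each variable on each element of the product mesh. No continuity is imposed. The tensor Legendre polynomials give an orthonormal basis of this space, with at most $L^C$ members in each cell. Put
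\[
\tG^\sigma:=\Pi\Gamma^\sigma\Pi,\qquad\tG:=\Pi\Gamma\Pi.
\]

A \emph{walk} $\pi$ is a sequence of cells $Q_1,\dots,Q_n$, $n\ge1$, called its \emph{visits}, together with a type $\sigma^i$ for each \emph{step} $(Q_i,Q_{i+1})$. Repetitions are allowed, and visits are always counted with multiplicity. The weight of $\pi$ between two fields $\phi,\phi'$ is
\begin{equation}\label{eq:weight}
\mathcal W(\pi;\phi,\phi'):=\big\langle\phi,\ \one_{Q_1}b\,\tG^{\sigma^1}\one_{Q_2}b\cdots\tG^{\sigma^{n-1}}\one_{Q_n}b\,\phi'\big\rangle .
\end{equation}

\begin{prop}\label{prop:walks}
For suitable constants $c_2$ and $C_2$ there are an integer $m\in[L,CL]$, and new laws for the $y_j$ with at most $L^C$ atoms each, such that the original value of $\E[F^r]$ differs by at most $e^{-L}$ from
\begin{equation}\label{eq:Z}
Z:=\sum_{\pi_1,\dots,\pi_r}\E\Big[\prod_{i=1}^r\mathcal W(\pi_i;b^{-1}\bq',b^{-1}\bq)\Big].
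\end{equation}
Here the expectation refers to the new laws, and the sum is over all $r$-tuples of walks with at least two visits each and at most $m$ visits in total.
\end{prop}
\begin{proof}
We begin with the laws. By the Lax--Milgram lemma, $F^r$ is holomorphic in any one parameter on a fixed complex neighbourhood of $[-1,1]$, and is bounded there by $CM^{dr}$. Its Chebyshev coefficients therefore decay geometrically. Replacing the laws one at a time by the measures in (l4) changes $\E[F^r]$ by at most $CM^{d+dr}e^{-cn}$. We take for $n$ a large multiple of $L$.

Next we show, uniformly in $\by$, that for $\xi\in\{\bw,\,b\bw+\bq\}$
\begin{equation}\label{eq:approx}
\|\xi-\Pi\xi\|\le(ML)^C(2^{-P}+\delta_0^{\,c}).
\end{equation}
Since $\Pi$ is a product of $d$ commuting univariate projections, it is enough to approximate $\xi$ in one variable $x_i$.

For the end intervals we use Meyers' argument \cite{Mey}. By Lemma~\ref{lem:kernel} and the Riesz--Thorin theorem, there is a $p>2$ with $\beta\|\Gamma\|_{L^p\to L^p}\le1-c$. Hence $\|\xi\|_{L^p}\le CM^{d/p}$. By H\"older's inequality, the $L^2$-norm of $\xi$ on the set where $x_i$ lies in an end interval is at most $CM^{d/2}\delta_0^{1/2-1/p}$.

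For any other interval $I$ we use a change of variables, as in the theory of shape holomorphy \cite{CSZ}. Let $\delta:=\dist(I,\kappa^{-1}\Z)$. Choose a smooth $\chi\colon\R\to[0,1]$ that equals one near $I$, is supported within $\delta/2$ of $I$, and satisfies $|\chi'|\le C/\delta$. For small real $\zeta$ the map
\[
\Phi(x):=x+\zeta\delta\chi(x_i)e_i
\]
preserves every subcube in (l2). The function $u\circ\Phi\in V$ solves the problem with coefficient $(a\circ\Phi)\det\Phi'\,(\Phi')^{-1}(\Phi')^{-\top}$ and source field $\det\Phi'\,(\Phi')^{-1}\bq\circ\Phi$. By (l1)--(l3) these extend holomorphically to $|\zeta|\le c$, and the coefficient remains uniformly coercive there. Thus $\nabla(u\circ\Phi)$ extends as an $L^2$-valued holomorphic function bounded by $CM^{d/2}$. On the slab $\{x_i\in I\}$ the map $\Phi$ is a translation, so Cauchy's estimate gives
\[
\|\partial_i^n\xi\|_{L^2(\{x_i\in I\})}\le CM^{d/2}\,n!\,(C/\delta)^n .
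\]
The Taylor polynomial of degree $P$ in $x_i$ has an error of at most $|I|^{P+1}\|\partial_i^{P+1}\xi\|/(P+1)!$ on this slab, which is at most $CM^{d/2}2^{-P}$ if $c_2$ is small. Summing over the $\mathcal O(ML)$ slabs proves \eqref{eq:approx}.

Let $\widetilde\bw$ solve $\widetilde\bw=\tG(b\widetilde\bw+\bq)$. Then $(1-\tG b)(\bw-\widetilde\bw)=(\Gamma-\tG)(b\bw+\bq)$, whence
\[
(1-\beta)\|\bw-\widetilde\bw\|\le\|(1-\Pi)\bw\|+\|(1-\Pi)(b\bw+\bq)\| .
\]
For large $C_2$, replacing $\Gamma$ by $\tG$ in \eqref{eq:F} thus changes $F^r$ by at most $e^{-L}/3$.

Finally, we multiply out the $r$-th power of the series. The terms whose indices $n$ add up to more than $m$ contribute at most $CM^{dr}\sum_{n>m}n^r\beta^n$, which is below $e^{-L}/3$ if $m$ is a large multiple of $L$. Inserting $b=\sum_Q\one_Qb$ and $\tG=\sum_\sigma\tG^\sigma$ in the other terms gives \eqref{eq:Z}.
\end{proof}

From now on $\E$ refers to the new laws.

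\section{Integration cost without decaying weights}\label{sec:cost}
We evaluate \eqref{eq:Z} by a recursion over boxes. Let $K$ and $J$ be the least powers of two with $K\ge m$ and $J\ge L^{1/(6d+1)}$, and let
\begin{equation}\label{eq:N}
N:=\frac{L\ln^3L}{J}.
\end{equation}
Note that $J^{6d}\le CN$. A \emph{box} is a product of intervals with integer end points. A \emph{dyadic cube} of side $t=2^i$ is a set $t(z+[0,1]^d)$ with $z\in\Z^d$. For a box $X\subset\overline D$, let $\ell(X)$ be the largest power of two not exceeding its longest side. We attach to $X$ a fine and a coarse length,
\[
h(X):=\max\{1,\ell(X)/K^3\},\qquad H(X):=\ell(X)/J^2 .
\]
We call $X$ a \emph{leaf} if $\ell(X)\le8J^2$.

\subsection{Choice of the cuts}
Suppose that $X$ is not a leaf, and that at most $K$ visits to cells of $X$ are given. Take the first of the longest sides of $X$, and identify each subinterval of it with the corresponding slab of $X$. Let $I_0$ be the leftmost dyadic interval of length $\ell(X)/8$ in the middle third of this side.

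As long as $|I_n|\ge8$ and $2^n\le K$, divide $I_n$ into eight equal parts. The two \emph{candidates} are the union of the second and third parts, and the union of the sixth and seventh parts. Let $I_{n+1}$ be the candidate with fewer visits, and the first one in case of a tie. We \emph{cut} $X$ at the midpoint of the last interval, and obtain two \emph{children} $X_1$ and $X_2$.

The cut is determined by the numbers of visits to $\mathcal O(\ln K)$ candidates. The end points of a candidate $I$ are multiples of $|I|/2$, and $|I|\ge\max\{2,\ell(X)/(32K^2)\}$. Hence these end points and the cut lie in $h(X)\Z$.

\begin{lem}\label{lem:cut}
For $t\ge1$, at most $16K\sqrt{t/\ell(X)}$ visits are to cells within distance $t$ of the cut. In particular, for any constant $C$ and large $L$, there is no visit within distance $Ch(X)$ of the cut when $h(X)>1$.
\end{lem}
\begin{proof}
The slab $I_n$ has at most $2^{-n}K$ visits, and contains every cell of $X$ at distance less than $|I_n|/8$ from the cut. The bound is trivial if $t\ge|I_0|/8$. Otherwise let $n$ be the largest index with $t<|I_n|/8$. If $2^n>K$, then $I_n$ has no visits. If not, then $I_{n+1}$ exists, and $t\ge|I_{n+1}|/8=4^{-n}\ell(X)/256$. This gives $2^{-n}\le16\sqrt{t/\ell(X)}$. For $t=C\ell(X)/K^3$ the bound is less than one.
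\end{proof}

Starting from $\overline D$, and applying the rule in each child to the visits that it contains, we obtain a binary tree of boxes that ends in leaves. Since a longest side is always cut in its middle third, the tree has the following properties.
\begin{enumerate}
\item[(T1)] The longest side decreases by a factor of at least $3/2$ within $d$ generations, and by at most $3$ in one generation. In particular the depth is $\mathcal O(L)$, and $H(X)\ge4$ for every child $X$.
\item[(T2)] If a face of a child of $X$ does not lie in $\partial D$, then its distance from both parallel faces of $D$ is at least $\ell(X)/3$.
\end{enumerate}

\subsection{Expansion of the broken steps}
A type $\sigma$ is \emph{allowed} in $X$ if $X$ touches $\{x_i=0\}\cup\{x_i=M\}$ for every $i$ with $\sigma_i=-1$. A step, or a walk, is \emph{in} $X$ if its cells lie in $X$ and its types are allowed in $X$. Every walk is in $\overline D$. A step is \emph{broken at} $X$ if it is in $X$ but in neither child.

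Consider a step $(Q,Q')$ of type $\sigma$ that is broken at $X$. Let $W\supset Q$ and $W'\supset Q'$ be the dyadic cubes of the largest common side $t\in[1,H(X)]$ whose centres satisfy
\begin{equation}\label{eq:adm}
|c_W-\sigma c_{W'}|_*\ge C_1t .
\end{equation}
If there are no such cubes, we call the step \emph{near} and put $t:=1$. Otherwise we \emph{deform} the step: in \eqref{eq:weight} we replace the block $\one_Q\Gamma^\sigma\one_{Q'}$ by the integral operator on $Q\times Q'$ with kernel
\begin{equation}\label{eq:deform}
\det\sigma\ \kk\Big(c_W-\sigma c_{W'}+\tau\big[(x-c_W)-\sigma(x'-c_{W'})\big]\Big)\,\sigma,\qquad\tau\in\mathbb C .
\end{equation}
Near steps, and steps that are never broken, are left unchanged. We denote the resulting weights by $\mathcal W_\tau$. Let $Z(\tau)$ be the sum \eqref{eq:Z} with these weights, where for each tuple of walks the tree is built from all the visits of that tuple. Then $Z(1)=Z$.

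\begin{prop}\label{prop:taylor}
The Taylor polynomial of degree $P$ of $Z(\tau)$ at $0$, evaluated at $\tau=1$, differs from $Z$ by at most $e^{-L}$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:kernel}, \eqref{eq:dist} and \eqref{eq:adm}, the block of any step $(Q,Q')$ is holomorphic on $|\tau|\le2$, with norm at most $C(1+\dist(Q,Q'))^{-d}$. This bound does not depend on the tree. Its sum over $Q'$ and $\sigma$ is at most $C\ln(2M)\le CL$. Hence $|Z(\tau)|\le M^{dr}(CL)^m\le e^{CL\ln L}$ on this disc. By Cauchy's estimate the error is at most $2^{-P}e^{CL\ln L}$.
\end{proof}

We may therefore compute modulo $\tau^{P+1}$.

Call a step broken at $X$ \emph{short} if it is near or if $t<H(X)$. For such a step, \eqref{eq:adm} fails for the cubes of side $1$ or $2t$, respectively. Thus $|x-\sigma x'|_*\le Ct<\ell(X)/3$ on $Q\times Q'$. If $Q$ and $Q'$ were in the same child, then $\sigma$ would not be allowed in that child, and this inequality would contradict (T2) and \eqref{eq:dist}. So they lie on opposite sides of the cut, and by \eqref{eq:dist}
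\begin{equation}\label{eq:short}
\text{the cells and cubes of a short step lie within distance $Ct$ of the cut.}
\end{equation}
By Lemma~\ref{lem:cut} it follows that, when $h(X)>1$, no step broken at $X$ is near or has $t<h(X)$.

\subsection{The recursion}\label{sec:rec}
The fields through which a box $X$ communicates with the rest of the domain will be called its \emph{ports}. They are the restrictions to $X$ of the following fields.
\begin{itemize}
\item \emph{Polynomial ports}: $\one_W(x)(x-c_W)^\alpha e_i$, where the monomial has total degree at most $P$, and $W$ is a dyadic cube that overlaps $X$ and has a side in $[h(X),H(X)]$.
\item \emph{Cell ports}, only if $h(X)=1$: the members of the basis of the range of $\Pi$ in the cells of $X$.
\item \emph{Data ports}: $b^{-1}\bq$ and $b^{-1}\bq'$. Under Assumption S we use instead $b^{-1}ae_i$ and $b^{-1}(x-c_X)^\alpha e_i$, with monomials of degree at most $\kappa+1$, where $c_X$ is the centre of $X$. Their span contains the former two fields.
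\end{itemize}
Cell ports and data ports are assigned the degree $0$. A box has at most $L^C$ ports.

The restriction of a port of $X$ to a child $X_i$ is a linear combination of ports of $X_i$. Indeed, a polynomial port of side greater than $H(X_i)$ is re-expanded on cubes of side $H(X_i)$, which does not raise the degree. Other polynomial ports and cell ports stay as they are, and data ports are expressed by data ports. We write $\hat\phi$ for the resulting coefficient vector of a port $\phi$ of $X$, indexed by the ports of both children.

A \emph{state} of $X$ is a triple $\mathfrak s=(\mu,\mathcal C,\by^*)$ of the following kind.
\begin{itemize}
\item $\mu$ is a multiset of at most $m$ ordered pairs $(\phi_1,\phi_1'),\dots,(\phi_n,\phi_n')$ of ports.
\item $\mathcal C$ is a set of \emph{constraints}. Each prescribes the number of visits, at most $m$, to the intersection of $X$ with a box whose corners lie in $h(X)\Z^d$. One of the constraints concerns $X$ itself.
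\item $\by^*$ prescribes the values of some parameters whose functions do not vanish on $X$. It is empty unless $h(X)=1$.
\end{itemize}
We define
\begin{equation}\label{eq:ZX}
Z(X,\mathfrak s):=\sum_{\pi_1,\dots,\pi_n}\E\Big[\prod_{i=1}^n\mathcal W_\tau(\pi_i;\phi_i,\phi_i')\ \Big|\ \by^*\Big].
\end{equation}
The sum is over the tuples of walks in $X$ whose visits, taken together, satisfy $\mathcal C$. A walk between two data ports is required to have at least two visits. The deformation refers to the tree with root $X$ that is built from all the visits of the tuple. The order of the pairs in $\mu$ is immaterial.

The function $Z(\tau)$ is a linear combination of $\mathcal O(m)$ values $Z(\overline D,\mathfrak s)$, in which $\mu$ consists of $r$ pairs of data ports, only the total number of visits is prescribed, and $\by^*$ is empty. We call these the \emph{root values}.

We now express \eqref{eq:ZX} by the same quantities for the children. Let $X$ not be a leaf, and make the following \emph{choices} in all possible ways.
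\begin{enumerate}
\item[(c1)] Choose successively the numbers of visits to the candidates, and add them to $\mathcal C$. This determines the cut.
\item[(c2)] If $h(X)=1$, choose the multiset of visits to cells within distance $\kappa$ of the cut. By Lemma~\ref{lem:cut} only multisets with at most $CK/J$ elements are needed. Add one constraint for each cell in the multiset, and one for the slab formed by all cells within distance $\kappa$ of the cut. Then choose the values of all parameters, not yet prescribed, whose functions do not vanish on the chosen cells, and add them to $\by^*$.
\item[(c3)] For every constraint, choose how its visits are divided between the two children.
\end{enumerate}
This gives constraints $\mathcal C_i$ for $X_i$. Duplicates are removed, and a choice is discarded if it prescribes two different numbers for the same set, or a positive number for a set without cells. Let $\by_i^*$ consist of the prescribed parameters whose functions do not vanish on $X_i$. Let $p$ be the probability of the values chosen in (c2), with $p=1$ if there are none.

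Given the cut, consider the sum of the blocks of all steps that are broken at $X$. When $h(X)>1$ we leave out those that are near or have $t<h(X)$, which we have seen do not occur. Modulo $\tau^{P+1}$ this sum can be written as
\begin{equation}\label{eq:Bmat}
\sum_{\phi,\phi'}B_{\phi\phi'}(\tau)\ \phi\,\langle\phi',\cdot\,\rangle ,
\end{equation}
where $\phi$ and $\phi'$ run over the ports of both children. To see this, note that whether a step is broken depends only on its type and on the children that contain its cells. Whether $(W,W')$ is the largest pair with \eqref{eq:adm} does not depend on the cells within $W$ and $W'$. Hence the deformed steps can be grouped into the sets $(W\cap X_i)\times(W'\cap X_{i'})$. On such a set the coefficient of $\tau^n$ in \eqref{eq:deform} is a polynomial of degree $n$ in $(x,x')$, and $\Pi$ leaves it unchanged for $n\le P$. The near steps are expanded in cell ports. By this construction and \eqref{eq:short}, the matrix $B$ has two properties.
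\begin{enumerate}
\item[(B1)] $B_{\phi\phi'}(\tau)$ is divisible by $\tau^{\deg\phi+\deg\phi'}$.
\item[(B2)] A polynomial port of $X_i$ of side $t<H(X_i)$ occurs in a non-zero entry only if it is supported within distance $Ct$ of the cut. The same holds for cell ports, with $t=1$.
\end{enumerate}

Introduce commuting indeterminates $R_{\phi\phi'}$ for all pairs of ports of the same child, and put $R_{\phi\phi'}=0$ for ports of different children. A monomial in them is a pair of multisets $(\mu_1,\mu_2)$, one for each child. Define coefficients by
\begin{equation}\label{eq:poly}
\prod_{(\phi,\phi')\in\mu}\Big(\sum_{n=0}^{m-1}\hat\phi^\top R\,(BR)^n\hat\phi'\Big)=\sum_{\mu_1,\mu_2}c_{\mu_1\mu_2}(\tau)\,R^{\mu_1}R^{\mu_2}.
\end{equation}

\begin{prop}\label{prop:rec}
Modulo $\tau^{P+1}$ we have
\begin{equation}\label{eq:rec}
Z(X,\mathfrak s)=\sum_{\text{choices}}p\sum_{\mu_1,\mu_2}c_{\mu_1\mu_2}(\tau)\ Z\big(X_1,(\mu_1,\mathcal C_1,\by_1^*)\big)\,Z\big(X_2,(\mu_2,\mathcal C_2,\by_2^*)\big),
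\end{equation}
where multisets with more than $m$ pairs are omitted.
\end{prop}
\begin{proof}
Every tuple of walks in \eqref{eq:ZX} agrees with exactly one choice of the visit numbers in (c1)--(c3). Fix this choice, and condition on the parameters in (c2), which produces the factor $p$.

Removing the broken steps decomposes a walk in $X$, in a unique way, into a sequence of walks in the children. Conversely, any such sequence can be joined by broken steps. Sum over the types of these steps and insert \eqref{eq:Bmat}. The weight of a walk with $n$ broken steps then becomes $\hat\phi^\top R(BR)^n\hat\phi'$, with the successive factors $R$ replaced by the matrices of weights of the successive pieces. The pieces in $X_i$ are restricted only by $\mathcal C_i$, and their deformation depends only on the visits in $X_i$. A pair of two data ports arises in a child only from an unbroken walk, so the requirement of two visits is passed on correctly.

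By (l1), a parameter that influences visited cells in both children influences a visited cell within distance $\kappa$ of the cut. If $h(X)=1$, such a parameter has been prescribed. If $h(X)>1$, there is no such cell by Lemma~\ref{lem:cut}. The conditional expectation therefore factorises over the two children. Summing over the pieces turns each monomial of \eqref{eq:poly} into the product in \eqref{eq:rec}. There are at most $m$ pieces, since each has a visit.
\end{proof}

There are still too many states, but most of them are not needed. A port of $X$ is \emph{regular} if it is a polynomial port of side $H(X)$ and of degree at most $J$. There are at most $CJ^{3d}$ regular ports. A state is \emph{small} if it has at most $N$ occurrences of ports that are not regular, at most $N$ constraints, and at most $N$ prescribed parameters. The multiplicities of the pairs of regular ports can be chosen in at most $(m+1)^{CJ^{6d}}$ ways, and each other item in at most $L^C$ ways. Hence the number of small states of a box is at most
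\begin{equation}\label{eq:count}
(m+1)^{CJ^{6d}}L^{CN}\le e^{CN\ln L}.
\end{equation}

\begin{prop}\label{prop:prune}
If in every application of \eqref{eq:rec} we keep only the terms in which both children have small states, then the root values do not change modulo $\tau^{P+1}$.
\end{prop}
\begin{proof}
Apply \eqref{eq:rec} repeatedly, down to leaves and to boxes without visits, and multiply out all the products \eqref{eq:poly}. A root value becomes a sum of terms, each of which carries a tree of boxes with states. It suffices to show that all states are small in a term that does not vanish modulo $\tau^{P+1}$.

In such a term, every leaf has a tuple of walks of non-zero weight that satisfies its constraints. Choose one for each leaf. The end cells of these walks lie in the supports of their ports. The visits of all the chosen walks satisfy every constraint in the tree. Consequently each cut is the one that our rule assigns to these visits, and Lemma~\ref{lem:cut} applies to it. Now fix a box $X$ of the tree, and let $Y$ run over its proper ancestors.

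\emph{Ports.} The state of $X$ contains at most $2r$ occurrences of data ports. The other occurrences of ports descend, by restriction and re-expansion, from distinct occurrences of ports in the factors $B_{\phi\phi'}$ at the ancestors. By (B1) their degrees add up to at most $P$. So at most $P/J$ of them have a degree greater than $J$.

A cell port, or a polynomial port of side less than $H(X)$, has never been re-expanded. By (B2) it is supported within distance $CH(X)$ of the cut of the ancestor $Y$ at which it arose. It also has a descendant in a leaf, so its support contains an end of a chosen walk, and each visit serves as an end at most twice. By Lemma~\ref{lem:cut} and (T1), the number of these occurrences is at most
\[
\sum_YCK\sqrt{H(X)/\ell(Y)}\le CK\sqrt{H(X)/\ell(X)}=CK/J .
\]
Altogether at most $2r+P/J+CK/J\le N$ occurrences are not regular.

\emph{Constraints and parameters.} By (T1), only $\mathcal O(\ln K)$ ancestors satisfy $h(Y)<2\ell(X)$. Each of them adds at most $CK/J$ constraints and parameters. The other ancestors add only constraints on slabs whose end points lie in $2\ell(X)\Z$. In each direction at most one hyperplane of this grid passes through $X$, so these slabs have at most $3^d$ distinct non-empty intersections with $X$. The total is at most $CK\ln K/J\le N$.
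\end{proof}

\subsection{The cost bound}
It remains to supply the numbers that enter the recursion.

\begin{lem}\label{lem:numbers}
The following numbers are bounded by $\exp(L^C)$, and can be computed within $e^{-n}$ in $(n+L)^C$ operations:
\begin{enumerate}
\item[(a)] $\int_Q\phi\cdot b\phi'$, for a cell $Q$, given parameter values, and two ports that are not both data ports;
\item[(b)] $\langle\phi,\Gamma^\sigma\phi'\rangle$, for cell ports $\phi$ and $\phi'$;
\item[(c)] the derivatives of $\kk$ of order at most $P$ at a point $z$ with $|z|_*\ge1$.
\end{enumerate}
\end{lem}
\begin{proof}
In (a), on each element of the mesh the integrand has the form $p_1+p_2a$ with polynomials $p_1,p_2$ of degree $\mathcal O(P)$. We replace $a$ by a Taylor polynomial and integrate exactly.

For (b) and (c) we use the identity $\nabla\Delta^{-1}\nabla\cdot=-\int_0^\infty\nabla^2e^{t\Delta}\dd t$ on the torus. For fixed $t$, the integrand is a product of $d$ factors. Each is a derivative of a univariate periodised Gaussian, evaluated at a point or integrated against two polynomials over two intervals. Such a factor is a rapidly convergent series of explicit terms in the exponential and error functions.

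In (b), the range $t<t_0$ corresponds to a Fourier multiplier bounded by $\min\{1,Ct_0|\xi|^2\}$. It contributes at most $Ct_0^{1/4}\|\phi\|_{H^{1/4}}\|\phi'\|_{H^{1/4}}\le t_0^{1/4}\exp(L^C)$. In (c), the integrand is bounded by $\exp(L^C)$. In both cases it decays like $e^{-ct/M^2}$ for $t\ge M^2$. Hence only $(n+L)^C$ intervals $[2^i,2^{i+1}]$ matter. The integrand is holomorphic in the sector $|\arg t|<\pi/4$, and is bounded there by $\exp(L^C)/|t|$. Gauss quadrature with $(n+L)^C$ nodes on each interval therefore suffices.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Suppose that Assumption L holds. Let $r\ge1$ be an integer, and let $6d/(6d+1)<\theta<1$. There is a deterministic algorithm that, for all $M\ge1$ and $0<\ep\le1/2$, computes $\E[\G(u)^r]$ and $\E[A_M]$ with an error of at most $\ep$ in at most
\begin{equation}\label{eq:cost1}
C\,M^d\exp\big(\ln^\theta(M/\ep)\big)
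\end{equation}
operations. If Assumption S also holds, then
\begin{equation}\label{eq:cost2}
C\exp\big(\ln^\theta(M/\ep)\big)
\end{equation}
operations suffice. The expectations refer to the original laws of the parameters, and $C$ depends only on $d$, $\kappa$, $r$ and $\theta$.
\end{theorem}
\begin{proof}
We list the boxes that can be reached from $\overline D$ by cuts. Proceeding from small boxes to large ones, we fill for each box a table indexed by its small states. We use \eqref{eq:rec} modulo $\tau^{P+1}$, pruned as in Proposition~\ref{prop:prune}. By Propositions~\ref{prop:walks}, \ref{prop:taylor} and \ref{prop:prune}, the root values give the original value of $\E[F^r]$ within $2e^{-L}$.

\emph{Cost of one table.} If a state prescribes no visits to $X$, its value is $0$ or $1$ and can be read off. A leaf has at most $CJ^{2d}$ cells and parameters. There we list all values of the parameters, and attach to each cell an indeterminate that counts its visits. The sum \eqref{eq:ZX} is then obtained by multiplying matrices of size $L^C$, formed from the numbers (a) and (b), and adding the coefficients that satisfy $\mathcal C$. This takes $e^{CJ^{2d}\ln L}$ operations.

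For any other box there are at most $e^{CN\ln L}$ choices. In \eqref{eq:poly}, the monomials in which a child has more than $m$ pairs, or more than $N$ occurrences of ports that are not regular, span an ideal. We compute in the quotient ring, whose dimension is at most $e^{CN\ln L}$ by \eqref{eq:count}, and we need $L^C$ ring operations. Thus a whole table costs at most $e^{CN\ln L}$ operations.

\emph{Number of tables.} The end points of the sides of a listed box $X$ lie in $h(X)\Z\cup\{M\}$, and the sides are shorter than $2K^3h(X)$. There are $\mathcal O(L)$ values of $\ell(X)$. Hence there are at most $M^dL^C$ boxes.

Suppose that Assumption S holds. Let two listed boxes $X$ and $X'$ differ by a translation in $\ell(X)\Z^d$, and suppose that in each direction in which this translation is non-zero, neither box touches $\partial D$. All allowed types have $\sigma_i=1$ in these directions. The translation therefore preserves the blocks of $\Gamma^\sigma$, the rule for the cuts, condition \eqref{eq:adm}, the ports and the law of the coefficient. So $X$ and $X'$ have the same table, and we keep only one of them. This leaves at most $L^C$ boxes.

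\emph{Accuracy of the input numbers.} In the expansion used for Proposition~\ref{prop:prune}, each tree has $\mathcal O(mL)$ boxes. A pruned root value is thus a sum of at most $\exp(L^C)$ products, each of at most $L^C$ factors that are bounded by $\exp(L^C)$. If the numbers in Lemma~\ref{lem:numbers} are computed within $\exp(-L^{C'})$, for a large constant $C'$, then the result changes by at most $e^{-L}$. This costs a power of $L$ for each number.

Finally, $CN\ln L\le CL^{6d/(6d+1)}\ln^4L\le L^\theta$ for large $L$.
\end{proof}

\section{Application to homogenisation and to a log-normal model}\label{sec:appl}
We return to the unit cube and to the original laws.

\subsection{The effective coefficient}
Fix a random field on $\R^d$ of the form described in Assumptions L and S, with unit cells, and let $A_M$ be formed from its restriction to $(0,M)^d$. The field is $\Z^d$-stationary and uniformly elliptic, and it has a finite range of dependence. Let $\bar a$ be its homogenised matrix. We use the following consequence of \cite[Theorem 2.4]{AKM}, obtained by rescaling to unit range of dependence and taking expectations. There are an integer $M_0$ and constants $\alpha,C>0$, depending only on $d$ and $\kappa$, such that
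\begin{equation}\label{eq:AKM}
\big|\E[A_M]-\bar a\big|\le CM^{-\alpha}\qquad\text{for }M=3^nM_0,\ n\ge0 .
\end{equation}

\begin{theorem}\label{thm:hom}
Suppose that Assumptions L and S hold, and let $6d/(6d+1)<\theta<1$. Then a deterministic algorithm computes $\bar a$ with an error of at most $\ep$ in $C\exp(\ln^\theta(1/\ep))$ operations. In particular the cost is $\mathcal O(\ep^{-\delta})$ for every $\delta>0$.
\end{theorem}
\begin{proof}
Take the least $M=3^nM_0$ for which the right-hand side of \eqref{eq:AKM} is at most $\ep/2$. Then $\ln(2M/\ep)\le C\ln(1/\ep)$. Apply \eqref{eq:cost2} with accuracy $\ep/2$ and a slightly smaller $\theta$.
\end{proof}

\subsection{Log-normal inclusions}
Let $d\ge2$. For $j=1,\dots,M^d$, let $\omega_j$ be the open cube that is concentric with the $j$-th cell and has one third of its side. We consider
\begin{equation}\label{eq:logn}
a(x,\by)=\exp\Big(\sum_{j}y_j\,\varsigma_j\one_{\omega_j}(x)\Big),\qquad0\le\varsigma_j\le\kappa,
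\end{equation}
with independent standard normal $y_j$. This coefficient is not uniformly elliptic, and for equal $\varsigma_j>0$ condition \eqref{eq:B} cannot hold uniformly in $M$. We reduce it to Theorem~\ref{thm:main} by analytic continuation. That separated inclusions permit continuation to infinite contrast goes back to Bruno \cite{Bru}, and the variable $\eta$ below is that of Eyre and Milton \cite{EM}.

\begin{theorem}\label{thm:logn}
Let $a$ be given by \eqref{eq:logn}, let $f$ and $g$ satisfy (l2), and let $6d/(6d+1)<\theta<1$. Then a deterministic algorithm computes $\E[\G(u)]$ and $\E[A_M]$ with an error of at most $\ep$ at the cost \eqref{eq:cost1}.

If all $\varsigma_j$ are equal and $f,g$ are polynomials, then the cost is \eqref{eq:cost2}. In this case $\E[A_M]$ converges along a sequence $M=3^nM_0$, and the limit can be computed within $\ep$ in $C\exp(\ln^\theta(1/\ep))$ operations.
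\end{theorem}
\begin{proof}
We may assume that $3$ divides $\kappa$. Let $t_j$ be the value of $a$ on $\omega_j$, and give $V$ the norm $\|\nabla v\|_{L^2}$. Let $V_0$ be the subspace of functions that are harmonic in every $\omega_j$. The decomposition $V=V_0\oplus\bigoplus_jH^1_0(\omega_j)$ is orthogonal for the form $\int a\nabla v\cdot\nabla v'$, whatever the $t_j$ are.

Let $\mathcal H$ be the space of $L^2$-fields on $\omega=\bigcup\omega_j$ that are gradients of harmonic functions. Define $S\colon V_0\to\mathcal H$ by $Sv=\nabla v|_\omega$. We claim that
\begin{equation}\label{eq:SS}
c\le SS^*\le1-c .
\end{equation}
The shell between $\omega_j$ and the boundary of its cell is a connected Lipschitz domain. A function on it can thus be extended into $\omega_j$ with a comparable Dirichlet integral, and the harmonic extension is the best one. Hence $\|Sv\|^2\le C(\|v\|^2-\|Sv\|^2)$, which is the upper bound. Conversely, a harmonic function on $\omega_j$ with mean zero has an extension that vanishes outside the cell and has a comparable Dirichlet integral. So $S$ has a right inverse of norm at most $C$, which is the lower bound.

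Put $\mathcal K:=2SS^*-1$, so that $\|\mathcal K\|\le1-c$ by \eqref{eq:SS}. Let $t$ and $\eta$ act on $\mathcal H$ by multiplication on $\omega_j$ by $t_j$ and by $\eta_j:=(t_j-1)/(t_j+1)\in(-1,1)$. On $V_0$ the equation has the operator $1+S^*(t-1)S$. By the Woodbury identity its inverse is $1-2S^*(1+\eta\mathcal K)^{-1}\eta S$. If $f_0,g_0\in V_0$ represent $f$ and $g$ on $V_0$, we obtain
\begin{align}
\G(u)&=\sum_j\frac{\gamma_j}{t_j}+\langle g_0,f_0\rangle-2\big\langle Sg_0,(1+\eta\mathcal K)^{-1}\eta Sf_0\big\rangle,\label{eq:Gu}\\
e\cdot A_Me&=e\cdot e+2\big\langle e\one_\omega,(1+\eta\mathcal K)^{-1}\eta\,e\one_\omega\big\rangle.\label{eq:Ae}
\end{align}
Here $\gamma_j$ is the output of the Dirichlet problem for $-\Delta$ on $\omega_j$. It is a fixed bilinear form in the polynomial coefficients of $f$ and $g$ on $\omega_j$, and this form is computed as in Lemma~\ref{lem:numbers}(b). The mean of the first sum in \eqref{eq:Gu} thus costs $M^dL^C$ operations. In the stationary case it costs $L^C$ operations, since $\gamma_j$ is then a polynomial in the position of the cell.

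Let $\Theta(\lambda)$ be the mean of the remaining part of \eqref{eq:Gu}, or of \eqref{eq:Ae}, with $\eta$ replaced by $\lambda\eta$. We need $\Theta(1)$. There is a constant $\varrho>1$ such that $\Theta$ is holomorphic and bounded by $C$ on $|\lambda|\le\varrho$. Put $\lambda_*:=\frac12\min\{1,\varrho-1\}$, and interpolate $\Theta$ at the points $\lambda_i=i\lambda_*/n$, $0\le i\le n$. Hermite's error formula and the Lagrange formula give explicit numbers $w_i$ with
\begin{equation}\label{eq:extra}
\Big|\Theta(1)-\sum_{i=0}^nw_i\Theta(\lambda_i)\Big|\le C(\varrho-\lambda_*)^{-n},\qquad\sum_{i=0}^n|w_i|\le(2e/\lambda_*)^n .
\end{equation}

For $0\le\lambda\le1/2$, replacing $\eta$ by $\lambda\eta$ amounts to giving the inclusions the independent conductivities $(1+\lambda\eta_j)/(1-\lambda\eta_j)\in[1/3,3]$. This is an affine model that satisfies Assumption L with a larger $\kappa$, and also Assumption S in the stationary case. Indeed, the new parameters are bounded holomorphic functions of the $y_j$ on a fixed strip, so (l4) is met by a truncated and normalised trapezoidal rule in $y_j$.

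Take $n=\lceil CL\rceil$. By Theorem~\ref{thm:main}, used with a slightly smaller $\theta$, we can compute each $\Theta(\lambda_i)$ within $e^{-C'L}$ at the stated cost; for \eqref{eq:Gu} we subtract the mean of the first sum for the new conductivities. Then \eqref{eq:extra} gives the first two assertions.

For the last assertion, note that \eqref{eq:AKM} holds uniformly in $\lambda\in[0,1/2]$. For two members $M'>M$ of the sequence $3^iM_0$, \eqref{eq:extra} gives
\[
|\E[A_{M'}]-\E[A_M]|\le C^{n}M^{-\alpha}+Ce^{-cn}\qquad\text{for all }n\ge1.
\]
Taking for $n$ a small multiple of $\ln M$ shows that $\E[A_M]$ converges at an algebraic rate. We conclude as in Theorem~\ref{thm:hom}.
\end{proof}

\section{Concluding remark}\label{sec:concl}
For locally supported systems with bounded parameters, expectations can be computed faster than any algebraic rate, at a cost almost linear in the number of parameters, and without a summability condition. The method is not a quadrature rule. It uses the kernel of the differential operator, and its constants are far too large for the algorithm to be practical as it stands.

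Two questions are left open. We have not tried to optimise the exponent $6d/(6d+1)$, and we have no matching lower bound. For normal parameters with touching or overlapping supports, the contrast that matters at accuracy $\ep$ is $\exp(C\sqrt L)$. The series \eqref{eq:F} then needs too many terms, and a further idea is required.

\end{document}
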